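\documentclass[reqno]{amsart}

\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\cc}{{\mathrm{c}}}
\newcommand{\dip}{\upsilon}
\newcommand{\Wr}{\mathsf{w}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}

\numberwithin{equation}{section}

\begin{document}

\title[Counting eigenvalues of one sign]{Counting eigenvalues of one sign for indefinite strings and Schr\"odinger operators}
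\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of negative eigenvalues of a Schr\"odinger operator from above and from below by the same isocapacitary quantity.
The bounds hold on every open set, in every dimension and for sign-changing potentials, which may be distributions.
For generalized indefinite strings, they are fully explicit and describe the positive and the negative spectrum separately.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the positive spectrum of the problem
\begin{align}\label{eqnSP}
 -\Delta f = z\,\omega f + z^2 \dip f
\end{align}
with Dirichlet boundary conditions on an open set $\Omega\subseteq\R^d$, where $\omega$ is a real distribution and $\dip$ is a non-negative measure.
For $\lambda>0$, let $N(\lambda)\in\N_0\cup\{\infty\}$ be the supremum of the dimensions of subspaces of $C_\cc^\infty(\Omega)$ on which the form
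\begin{align}\label{eqnQ}
 Q_\lambda(f) = \int_\Omega |\nabla f|^2 dx - \lambda\,\omega(f^2) - \lambda^2\dip(f^2)
\end{align}
is negative definite.
When $\Omega=(0,L)$, equation~\eqref{eqnSP} describes a {\em generalized indefinite string}~\cite{EK16} and $N(\lambda)$ counts its spectrum in $(0,\lambda)$.
When $\dip$ vanishes, $N(\lambda)$ is the number of negative eigenvalues of the Schr\"odinger operator $-\Delta-\lambda\omega$.
We ask how $N(\lambda)$ can be read off the coefficients if nothing is assumed about the sign of $\omega$ or about the negative spectrum of~\eqref{eqnSP}.

Much is known when $\omega$ is non-negative.
In one dimension, there are the oscillation criteria of E.~Hille~\cite{Hi} and Z.~Nehari~\cite{Ne} and the discreteness criterion of I.~S.~Kac and M.~G.~Krein~\cite{KK}.
In any dimension, the isocapacitary inequality of V.~Maz'ya~\cite{Ma} decides whether $N(\lambda)$ vanishes, up to a factor four in $\lambda$.
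On $\R^d$ with $d\geq3$, C.~Fefferman and D.~H.~Phong~\cite{Fe} as well as R.~Kerman and E.~Sawyer~\cite{KS} estimated eigenvalues from both sides by counting cubes.
In the plane, the upper bounds in~\cite{GN}, \cite{Sh} and the lower bounds in~\cite{GNY} do not match in general, although the condition $N(\lambda)=O(\lambda)$ has been characterized for radial potentials~\cite{LS}.

Much is also known when eigenvalues of both signs are counted together.
J.~Eckhardt and A.~Kostenko~\cite{EK} used results from~\cite{AJPR} to characterize the generalized indefinite strings whose spectrum is discrete or satisfies $\sum|\lambda|^{-p}<\infty$ for a given $p>1$.
For canonical systems, we refer to~\cite{RW} and, for smaller exponents, to~\cite{LRW}.
In higher dimensions, V.~Maz'ya and I.~Verbitsky~\cite{MV} characterized boundedness and compactness of the form $\omega(f^2)$ with respect to the Dirichlet integral.

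Neither group of results settles our question.
Discarding the negative part of $\omega$ destroys cancellations, and it makes no sense for a distribution.
On the other hand, a condition that is invariant under $\omega\mapsto-\omega$ can not see that a large negative part suppresses positive eigenvalues.
For the one-sided problem, it is known that non-negativity of $Q_\lambda$ amounts to solvability of a Riccati inequality (see~\cite{JMV}), and semibounded canonical systems have been studied in~\cite{RS}.
There are also two-sided eigenvalue bounds in terms of the solution of an auxiliary equation, the landscape function, for non-negative potentials~\cite{DFM} and for potentials of Kato class~\cite{BFS}.
We are not aware of matching bounds for $N(\lambda)$ that apply to general sign-changing coefficients, even in one dimension.

Our main result provides such bounds.
For smooth open sets $E\Subset G\Subset\Omega$, let $T$ be the equilibrium potential of the condenser $(E,G)$ and put
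\begin{align}\label{eqnEn}
 \en(E) = \sup\biggl\{ 2\,\omega(k) - \int_E|\nabla k|^2dx \,\biggm|\, k\in C_\cc^\infty(E),~k\geq0\biggr\}.
\end{align}
Let $M(\lambda)$ be the largest number of condensers with pairwise disjoint sets $G$ and
\begin{align}\label{eqnUnstable}
 \lambda^2\en(E) + \lambda^2\dip(E) + \lambda\,\omega(T^2) > \capa(E,G).
\end{align}
We prove in Theorem~\ref{thmMain} that
\begin{align}\label{eqnMain}
 M(\lambda)\leq N(\lambda)\leq C_d\, M(C_d\lambda), \quad \lambda>0,
\end{align}
where the constant $C_d$ depends only on the dimension.
For strings, the upper bound improves to $M(35\lambda)$, and~\eqref{eqnUnstable} becomes an explicit inequality in four real parameters.
This yields criteria for the positive spectrum alone to stay away from zero, to be discrete or to be summable.
For Schr\"odinger operators, we obtain a characterization of one-sided form bounds, a criterion for $N(\lambda)=O(\lambda^p)$ that includes the planar case, and a criterion of Molchanov type for potentials that are not bounded from below.
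Like the classical results mentioned above, ours lose a constant factor in $\lambda$ and do not locate critical couplings exactly.

The proof has two steps.
The first one shows that a negative direction of $Q_\lambda$ produces a condenser with~\eqref{eqnUnstable}.
It uses Maz'ya's truncation along dyadic level sets~\cite{Ma}, \cite{Ma05}.
Since a pointwise majorant of $f^2$ is useless when $\omega$ changes sign, we decompose $f^2$ exactly into squares of equilibrium potentials and non-negative remainders.
The second step turns a negative subspace into a proportional number of negative directions with disjoint supports.
Here a double obstacle problem replaces the potential by two non-negative measures, in such a way that the attractive one may be multiplied by a large constant.
These measures are then treated by combining three known devices: the diagonal of a spectral projection is used as a measure as in~\cite{LOT}, this measure is distributed over annuli as in~\cite{Ko}, \cite{GNY}, and mean value conditions are imposed as in~\cite{Fe}.

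The article is arranged as follows.
Section~\ref{secStrings} identifies $N(\lambda)$ with the counting function of a string.
The two steps of the proof are carried out in Section~\ref{secCond} and Section~\ref{secLoc}.
The main theorems are stated and proved in Section~\ref{secMain}, and Section~\ref{secSchr} applies them to Schr\"odinger operators.
Appendix~\ref{appAnn} contains the statement of the result on annuli that we need.

\subsection*{Notation}

Functions are real-valued except in Section~\ref{secStrings} and they are extended by zero to all of $\R^d$.
We write $\|\cdot\|$ for the norm in $L^2(\R^d)$.
If $d=1$, then $\Omega$ is taken to be an interval.
For an open set $O$, let $\cF(O)$ be the algebra of bounded functions in $H^1(\R^d)$ with compact support in $O$.

A distribution $\omega$ on $\Omega$ is called {\em admissible} if $\omega=\omega_0+\mathrm{div}\,F$ with a real function $\omega_0\in L^1_\loc(\Omega)$ and a real vector field $F\in L^2_\loc(\Omega)$.
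This includes all real elements of $L^1_\loc(\Omega)$ and of $H^{-1}_\loc(\Omega)$, and hence all real Radon measures when $d=1$.
We extend such a distribution to $\cF(\Omega)$ by
\begin{align}
 \omega(h) = \int_\Omega \omega_0 h - F\cdot\nabla h\,dx.
\end{align}
By Rellich's theorem and dominated convergence, it has the following property:
\begin{enumerate}[label=(C), ref=(C), leftmargin=*]
\item\label{itmC} If $h_k\to h$ weakly in $H^1(\R^d)$, where the functions $h_k$ are uniformly bounded and supported in one compact subset of $\Omega$, then $\omega(h_k)\to\omega(h)$.
\end{enumerate}

Throughout, $\omega$ is an admissible distribution and $\dip$ is a non-negative Radon measure that is admissible.
Mollification and~\ref{itmC} show that $\dip(h)\geq0$ for non-negative $h\in\cF(\Omega)$ and that $\dip(h)=\int h\,d\dip$ if $h\in\cF(\Omega)$ is continuous.
They also show that $N(\lambda)$ does not change when $C_\cc^\infty(\Omega)$ is replaced with $\cF(\Omega)$.
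Because $\lambda^{-1}Q_\lambda(f)$ is non-increasing in $\lambda$, the function $N$ is non-decreasing.

\section{Generalized indefinite strings}\label{secStrings}

We recall the setting of~\cite{EK16} and~\cite{EK}.
A generalized indefinite string $(L,\omega,\dip)$ consists of a length $L\in(0,\infty]$, a distribution
\begin{align}
 \omega(h) = -\int_0^L \Wr(x)h'(x)dx
\end{align}
with a real-valued function $\Wr\in L^2_\loc[0,L)$, and a non-negative measure $\dip$ on $[0,L)$ that is finite on compact sets.
Both coefficients are admissible on $\Omega=(0,L)$.
Let $\dot H^1_0[0,L)$ be the completion of $C_\cc^\infty(0,L)$ with respect to the norm $\|f'\|$ and
\begin{align}
 \cH = \dot H^1_0[0,L)\times L^2([0,L);\dip).
\end{align}
A pair $(f,g)\in\cH\times\cH$ belongs to the linear relation $\T$ if $f_2=g_1$ almost everywhere with respect to $\dip$ and
\begin{align}\label{eqnT}
 \int_0^L f_1'h'dx = \omega(g_1h) + \int_{[0,L)} g_2h\,d\dip, \quad h\in C_\cc^\infty(0,L).
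\end{align}
This relation is self-adjoint by~\cite[Section~4]{EK16}, and its spectrum $\sigma$ is the spectrum of the string.
Replacing $\omega$ with $-\omega$ turns $\sigma$ into $-\sigma$, so it is enough to study the positive spectrum.

\begin{proposition}\label{propIndex}
 For each $\lambda>0$, the spectral projection of $\T$ for the interval $(0,\lambda)$ has rank $N(\lambda)$.
\end{proposition}

\begin{proof}
Let $\cC$ be the dense subspace of all $h\in\cH$ such that $h_1\in C_\cc^\infty(0,L)$ and $h_2$ vanishes near $L$.
We define an operator $\mathrm{B}$ with domain $\cC$ by
\begin{align*}
 \spr{g}{\mathrm{B}h}_\cH = \omega(g_1h_1^\ast) + \int_{[0,L)} g_2h_1^\ast + g_1h_2^\ast\,d\dip, \quad g\in\cH,
\end{align*}
which is possible as the right-hand side is bounded in $g$.
Comparison with~\eqref{eqnT} gives $\mathrm{B}^\ast=\T^{-1}$.
Hence $\T^{-1}$ is a self-adjoint operator and $\cC$ is a core for it.

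The projection in the claim is the spectral projection $\mathrm{P}$ of $\T^{-1}$ for $(1/\lambda,\infty)$.
Its rank is the supremum of the dimensions of subspaces of $\cC$ on which
\begin{align}\label{eqnSchur}
 \|h\|_\cH^2 - \lambda\spr{\mathrm{B}h}{h}_\cH = Q_\lambda(h_1) + \int_{[0,L)}|h_2-\lambda h_1|^2d\dip
\end{align}
is negative definite, where $Q_\lambda$ is extended to a Hermitian form.
Indeed, $\mathrm{P}$ is injective on any such subspace.
Conversely, a finite dimensional subspace in the range of the spectral projection for $(1/\lambda,r)$ with finite $r$ can be approximated by subspaces of $\cC$ in the graph norm.
Finally, the map $h\mapsto h_1$ takes a negative subspace for~\eqref{eqnSchur} injectively to one for $Q_\lambda$, and the map $h_1\mapsto(h_1,\lambda h_1)$ does the reverse.
\end{proof}

\section{Unstable condensers}\label{secCond}

A {\em condenser} in an open set $O\subseteq\Omega$ is a pair $(E,G)$ of non-empty bounded open sets with smooth boundaries such that $\overline{E}\subset G$ and $\overline{G}\subset O$.
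Its {\em potential} $T$ is the Lipschitz function that equals one on $\overline{E}$, vanishes outside of $G$ and is harmonic in $G\backslash\overline{E}$.
One has $0\leq T\leq1$, and the capacity $\capa(E,G)=\|\nabla T\|^2$ is the least Dirichlet integral among all Lipschitz functions that equal one on $E$ and vanish outside of $G$.
Condensers are said to be {\em disjoint} if their sets $G$ are.

The number $\en(E)\in[0,\infty]$ in~\eqref{eqnEn} is monotone in $E$ and additive over disjoint open sets.
The supremum may be taken over all continuous non-negative $k\in\cF(\Omega)$ that vanish outside of $E$, as one sees by mollifying $(k-\varepsilon)_+$.
For such $k$ and all $c$, $\lambda>0$, inserting $k/(2c\lambda)$ gives
\begin{align}\label{eqnYoung}
 \lambda\,\omega(k) \leq c\lambda^2\en(E) + \frac{1}{4c}\|\nabla k\|^2.
\end{align}

\begin{definition}
 A condenser $(E,G)$ is {\em unstable at $\lambda>0$} if it satisfies~\eqref{eqnUnstable}.
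 The supremum of the sizes of disjoint families of such condensers in $\Omega$ is $M(\lambda)$.
\end{definition}

Solving a quadratic inequality, we see that $(E,G)$ is unstable at $\lambda$ if and only if $\lambda$ is greater than
\begin{align}\label{eqnLambda}
 \Lambda(E,G) = \frac{2\,\capa(E,G)}{\omega(T^2)+\sqrt{\omega(T^2)^2+4(\en(E)+\dip(E))\,\capa(E,G)}} \in[0,\infty].
\end{align}

\begin{proposition}\label{propNec}
 If the condenser $(E,G)$ is unstable at $\lambda$, then $Q_\lambda(h)<0$ for some Lipschitz function $h$ that vanishes outside of $G$.
\end{proposition}

\begin{proof}
Since $\lambda^2\en(E)$ is the supremum of $\lambda\omega(k)-\frac14\|\nabla k\|^2$, there is a non-negative function $k\in C_\cc^\infty(E)$ with
\begin{align*}
 \lambda\,\omega(T^2+k) + \lambda^2\dip(E) > \|\nabla T\|^2 + \frac14\|\nabla k\|^2.
\end{align*}
The function $h=T+\sqrt{1+k}-1$ satisfies $h^2=T^2+k$ because $T=1$ on $E$.
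It also satisfies $\dip(h^2)\geq\dip(E)$ and $\|\nabla h\|^2\leq\|\nabla T\|^2+\frac14\|\nabla k\|^2$.
\end{proof}

The converse holds up to an absolute factor in $\lambda$.

\begin{proposition}\label{propSuff}
 Let $O\subseteq\Omega$ be open.
 If $Q_\lambda(f)<0$ for some $f\in\cF(O)$, then some condenser in $O$ is unstable at $35\lambda$.
\end{proposition}

\begin{proof}
Suppose that no condenser in $O$ is unstable at $\kappa=35\lambda$.
It suffices to show that $Q_\lambda(f)\geq0$ for every $f\in C_\cc^\infty(O)$.
By Sard's theorem, there is an $s>0$ such that the numbers $\pm t_j$ with $t_j=2^js$ are regular values of $f$ for all $j\in\Z$.
We put
\begin{align*}
 G_j & = \{|f|>t_j\}, & D_j & = \int_{G_j\backslash G_{j+1}}|\nabla f|^2dx,
\end{align*}
and let $T_j$ be the potential of $(G_{j+1},G_j)$, with $T_j=0$ if $G_{j+1}$ is empty.
Comparing $T_j$ with $t_j^{-1}\min((|f|-t_j)_+,t_j)$ yields
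\begin{align}\label{eqnCapD}
 t_j^2\|\nabla T_j\|^2\leq D_j.
\end{align}

The functions $g_j=\min(f^2,t_{j+1}^2)-\min(f^2,t_j^2)$ add up to $f^2$.
Each $g_j$ takes values in $[0,3t_j^2]$, vanishes outside of $G_j$ and equals $3t_j^2$ on $G_{j+1}$.
As $T_{j+1}$ vanishes outside of $G_{j+1}$, the Lipschitz function
\begin{align*}
 r_j = g_j - 3t_j^2\,T_{j+1}^2
\end{align*}
is non-negative and vanishes outside of $G_j$.
The gradients of its two summands live on disjoint sets, so that~\eqref{eqnCapD} gives
\begin{align}\label{eqnRem}
 \|\nabla r_j\|^2 \leq 16t_j^2D_j + 36t_j^4\|\nabla T_{j+1}\|^2 \leq t_j^2(16D_j+9D_{j+1}).
\end{align}
Shifting the index of the terms $3t_j^2T_{j+1}^2$ by two, we arrive at
\begin{align}\label{eqnDecomp}
 f^2 & = \sum_{j\in\Z}\bigl(c_jT_{j-1}^2+r_j\bigr), & c_j & = \frac{3}{16}t_j^2.
\end{align}
The terms vanish for large $j$ and are of order $t_j$ in $H^1(\R^d)\cap L^\infty(\R^d)$ as $j\to-\infty$.
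By~\ref{itmC}, we may thus apply $\omega$ to the series term by term.

If $G_j$ is not empty, then we use~\eqref{eqnYoung} for $r_j$ with $c=c_j$, followed by the fact that $(G_j,G_{j-1})$ is not unstable at $\kappa$, to get
\begin{align*}
 \kappa\,\omega\bigl(c_jT_{j-1}^2+r_j\bigr) + c_j\kappa^2\dip(G_j) & \leq c_j\|\nabla T_{j-1}\|^2 + \frac{1}{4c_j}\|\nabla r_j\|^2 \\
  & \leq \frac34D_{j-1} + \frac43(16D_j+9D_{j+1}).
\end{align*}
Otherwise, the left-hand side is zero.
Since $g_j\leq16c_j$ on $G_j$, the sum of all $c_j\dip(G_j)$ is at least $\frac1{16}\dip(f^2)$.
Summation over $j$ therefore gives
\begin{align*}
 \kappa\,\omega(f^2) + \frac{\kappa^2}{16}\dip(f^2) \leq \biggl(\frac34+\frac{100}{3}\biggr)\|\nabla f\|^2 \leq 35\|\nabla f\|^2,
\end{align*}
and dividing by $35$ shows that $Q_\lambda(f)\geq0$.
\end{proof}

For strings, all quantities in~\eqref{eqnUnstable} can be computed.
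The formula for $\en$ below is the classical description of the best monotone approximation in $L^2$; see~\cite{BBBB}.

\begin{lemma}\label{lemOneD}
 Let $(L,\omega,\dip)$ be a generalized indefinite string.
\begin{enumerate}[label=(\roman*), ref=(\roman*), leftmargin=*, widest=ii]
\item\label{itmOneDi} In the definition of $M(\lambda)$, one may restrict to condensers with $E=(a,b)$ and $G=(\alpha,\beta)$, where $0<\alpha<a<b<\beta<L$.
\item For these condensers, one has
\begin{align}
 \capa(E,G) & = \frac{1}{a-\alpha}+\frac{1}{\beta-b}, \label{eqnOneCap}\\
 \omega(T^2) & = 2\int_b^\beta\frac{\beta-x}{(\beta-b)^2}\Wr(x)dx - 2\int_\alpha^a\frac{x-\alpha}{(a-\alpha)^2}\Wr(x)dx, \\
 \en(E) & = \int_a^b\bigl(\Wr(x)-\hat W'(x)\bigr)^2dx, \label{eqnOneEn}
\end{align}
where $\hat W$ is the least concave majorant of $W(x)=\int_a^x\Wr(t)dt$ on $[a,b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
All terms in~\eqref{eqnUnstable} are additive over the components of $G$.
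If $(E,G)$ is unstable, then so is its part in one component.
Replacing this part of $E$ with its convex hull leaves the potential unchanged and does not decrease $\en$ or $\dip$, which proves~\ref{itmOneDi}.
The potential is then affine on $[\alpha,a]$ and on $[b,\beta]$, which gives the first two formulas.

The function $\phi=\hat W-W$ is non-negative, absolutely continuous and vanishes at $a$ and $b$.
On each component of $\{\phi>0\}$, the derivative $\hat W'$ is equal to the mean of $\Wr$ over this component, and $\hat W'=\Wr$ almost everywhere on $\{\phi=0\}$.
Hence $\hat W'$ is square integrable and orthogonal to $\phi'$.
Since $\hat W'$ is non-increasing, every non-negative $k\in C_\cc^\infty(a,b)$ satisfies
\begin{align*}
 \omega(k) = \int_a^b(\phi'-\hat W')k'dx \leq \int_a^b\phi'k'dx.
\end{align*}
It follows that $2\omega(k)-\|k'\|^2\leq\|\phi'\|^2$, and $k=\phi$ gives equality.
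\end{proof}

\section{Localization of negative subspaces}\label{secLoc}

In this section, we fix an admissible distribution $V$ and a subspace $\cL$ of $C_\cc^\infty(\Omega)$ of finite dimension $n\geq1$ such that
\begin{align}\label{eqnNegSub}
 \|\nabla f\|^2 < V(f^2), \quad f\in\cL\backslash\{0\}.
\end{align}
We want to find many functions with disjoint supports that satisfy a similar inequality.
In one dimension, this is a variational form of Sturm's theorem.

\begin{proposition}\label{propSturm}
 If $d=1$, then there are $n$ disjoint open intervals $O_j\subseteq\Omega$ and functions $h_j\in\cF(O_j)$ with $\|h_j'\|^2<V(h_j^2)$.
\end{proposition}

\begin{proof}
Choose $[x_0,y]\subset\Omega$ such that $\cL\subseteq C_\cc^\infty(x_0,y)$, as well as $\theta>1$ such that $V(f^2)>\theta\|f'\|^2$ for all non-zero $f\in\cL$.
For $x_0\leq s\leq x\leq y$, we put
\begin{align*}
 \ell(s,x) = \sup\bigl\{V(f^2)\,\big|\,f\in H_0^1(s,x),~\|f'\|\leq1\bigr\},
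\end{align*}
so that $\ell(s,s)=0$.
As a function of $x$, this is non-decreasing, left-continuous by density of $C_\cc^\infty(s,x)$, and right-continuous by weak compactness and~\ref{itmC}.
As long as $\ell(x_i,y)>\theta$, we can thus pick $x_{i+1}\in(x_i,y)$ with $\ell(x_i,x_{i+1})=\theta$.

Suppose that $\ell(x_i,y)\leq\theta$ for some $i<n$.
There is a non-zero $f\in\cL$ that vanishes at $x_1,\ldots,x_i$, and splitting it at these points gives the contradiction $V(f^2)\leq\theta\|f'\|^2$.
So the points $x_1,\ldots,x_n$ exist and the intervals $(x_{j-1},x_j)$ have the required property.
\end{proof}

In higher dimensions, we first treat differences of two non-negative measures.
Note that the attractive measure is multiplied by a large constant in the conclusion, whereas the repulsive one is not.

\begin{lemma}\label{lemTwo}
 For each $d\geq2$, there is a constant $B\geq1$ with the following property.
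 Let $\rho$ and $\nu$ be non-negative Radon measures on an open set $U\subseteq\R^d$ such that $\rho$ has no atoms.
 If $\cL\subseteq C_\cc^\infty(U)$ has dimension $n\geq1$ and
 \begin{align}\label{eqnTwoHyp}
  \frac12\|\nabla f\|^2+\nu(f^2)<\rho(f^2), \quad f\in\cL\backslash\{0\},
 \end{align}
 then there are at least $n/B$ disjoint open sets $O_j\subseteq U$ and Lipschitz functions $f_j$ with compact support in $O_j$ such that
 \begin{align}\label{eqnTwoCon}
  \|\nabla f_j\|^2+\nu(f_j^2)<B\rho(f_j^2).
 \end{align}
\end{lemma}

\begin{proof}
By a shell, we mean a set $S=\{r<|x-a|<\frac32r\}$ with $r>0$.
Shells are connected as $d\geq2$, so the Poincar\'e inequality and scaling provide a constant $P$, depending only on $d$, such that
\begin{align}\label{eqnPoincare}
 \frac{4}{r^2}\int_Sf^2dx\leq P\int_S|\nabla f|^2dx \quad\text{whenever}\quad \int_Sf\,dx=0.
\end{align}
With the constant $c\in(0,1]$ from Theorem~\ref{thmGNY}, we put $K=4+4P$ and $B=40K/c$.
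Let $k$ be the integer part of $cn/5$.
If $k=0$, then $n\leq B$ and one non-zero function from $\cL$ is enough.
We may thus assume that $k\geq1$, so that $k\geq cn/10$.

In view of~\eqref{eqnTwoHyp}, there is a basis $e_1,\ldots,e_n$ of $\cL$ that is orthonormal in $L^2(U;\rho)$.
The measure
\begin{align*}
 m=(e_1^2+\cdots+e_n^2)\,\rho
\end{align*}
does not depend on the choice of this basis, has no atoms and has total mass $n$.
Theorem~\ref{thmGNY} yields annuli $A_j=\{r_j\leq|x-a_j|<R_j\}$ for $j=1,\ldots,k$ such that $m(A_j)\geq5$ and the sets $2A_j$ are disjoint.
Let $\chi_j$ be the continuous function that equals one on $A_j$, is affine in $|x-a_j|$ on the shells
\begin{align*}
 & \bigl\{\tfrac23r_j<|x-a_j|<r_j\bigr\}, & & \bigl\{R_j<|x-a_j|<\tfrac32R_j\bigr\},
\end{align*}
and vanishes elsewhere.
The first shell is absent when $r_j=0$.
The support of $\chi_j$ lies in the interior of $2A_j$.

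Let $\cL'$ be the space of all functions in $\cL$ that have zero Lebesgue integral over each of these at most $2k$ shells.
We choose the basis such that $e_1,\ldots,e_{n'}$ span $\cL'$ and put $m'=(e_1^2+\cdots+e_{n'}^2)\rho$.
The measure $m-m'$ is non-negative and has total mass $n-n'\leq2k$.
It can therefore assign mass greater than four to at most $k/2$ of the annuli.
For all other indices $j$, we have
\begin{align}\label{eqnMass}
 \sum_{i=1}^{n'}\rho\bigl((\chi_je_i)^2\bigr)\geq m'(A_j)\geq1.
\end{align}

For $i\leq n'$, inequality~\eqref{eqnPoincare} gives
\begin{align*}
 \|\nabla(\chi_je_i)\|^2\leq(2+2P)\int_{2A_j}|\nabla e_i|^2dx.
\end{align*}
Since the sets $2A_j$ are disjoint, it follows from~\eqref{eqnTwoHyp} that the numbers
\begin{align*}
 X_j=\sum_{i=1}^{n'}\Bigl(\|\nabla(\chi_je_i)\|^2+\nu\bigl((\chi_je_i)^2\bigr)\Bigr)
\end{align*}
add up to at most $Kn$.
Thus $X_j\geq4Kn/k$ holds for at most $k/4$ indices.
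This leaves at least $k/4\geq n/B$ indices $j$ for which~\eqref{eqnMass} holds and $X_j<4Kn/k\leq B$.
For each of them, some $f_j=\chi_je_i$ satisfies~\eqref{eqnTwoCon}, and we let $O_j$ be the intersection of $U$ with the interior of $2A_j$.
\end{proof}

If Lemma~\ref{lemTwo} is applied to the positive and the negative part of a potential, then its conclusion says nothing about multiples of this potential.
The decomposition in the next proof is chosen so that one can return from~\eqref{eqnTwoCon} to $V$.

\begin{proposition}\label{propLoc}
 For each $d\geq2$, there is a constant $C\geq1$ such that~\eqref{eqnNegSub} implies the existence of at least $n/C$ disjoint open sets $O_j\subseteq\Omega$ and functions $h_j\in\cF(O_j)$ with
 \begin{align}
  \|\nabla h_j\|^2<C\,V(h_j^2).
 \end{align}
\end{proposition}

\begin{proof}
With the constant $B$ from Lemma~\ref{lemTwo}, we put $a=2B$ and $\delta=1/(16B)$.
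Let $U$ be a bounded open set with $\overline{U}\subset\Omega$ and $\cL\subseteq C_\cc^\infty(U)$.
On the convex set
\begin{align*}
 \mathcal{K}=\bigl\{k\in H_0^1(U)\,\big|\,0\leq k\leq\delta\bigr\}\subset\cF(\Omega),
\end{align*}
the functional $\frac12\|\nabla k\|^2-V(k)$ is coercive and, by~\ref{itmC}, weakly lower semicontinuous.
Hence it has a minimizer $\phi$.
The admissible distribution
\begin{align*}
 R(h)=V(h)-\int\nabla\phi\cdot\nabla h\,dx
\end{align*}
then satisfies $R(k-\phi)\leq0$ for all $k\in\mathcal{K}$.
If $\zeta\in C_\cc^\infty(U)$ takes values in $[0,1]$, then $\phi-\zeta\phi$ and $\phi+\zeta(\delta-\phi)$ belong to $\mathcal{K}$.
Consequently, the formulas
\begin{align}\label{eqnMuNu}
 \mu(\zeta) & = \frac1\delta R(\zeta\phi), & \nu(\zeta) & = -\frac1\delta R(\zeta(\delta-\phi)),
\end{align}
define non-negative Radon measures $\mu$ and $\nu$ on $U$ with $R(\zeta)=\mu(\zeta)-\nu(\zeta)$.
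By~\ref{itmC}, these identities remain valid for Lipschitz functions $\zeta$ with compact support in $U$.
The measure $\mu$ has no atoms.
Indeed, as $d\geq2$, for every $x\in U$ there are $\zeta_i\in C_\cc^\infty(U)$ with values in $[0,1]$ such that $\zeta_i(x)=1$ and $\zeta_i\to0$ in $H^1(\R^d)$, and then $\mu(\zeta_i)\to0$ by~\eqref{eqnMuNu} and~\ref{itmC}.

Let us now introduce the measure $\rho=\mu+2|\nabla\phi|^2dx$.
For $f\in\cL$, we have
\begin{align*}
 V(f^2)=2\int f\,\nabla\phi\cdot\nabla f\,dx+\mu(f^2)-\nu(f^2)\leq\frac12\|\nabla f\|^2+\rho(f^2)-\nu(f^2),
\end{align*}
so that~\eqref{eqnNegSub} implies~\eqref{eqnTwoHyp}.
Let $O_j$ and $f_j$ be provided by Lemma~\ref{lemTwo}.
We fix $j$, write $f=f_j$ and consider the function
\begin{align*}
 h=\Bigl(1+\frac{a}{\delta}\phi\Bigr)^{1/2}f\in\cF(O_j).
\end{align*}
From~\eqref{eqnMuNu}, we get $R(h^2)=(1+a)\mu(f^2)-\nu(f^2)$.
Since $1+a\phi/\delta\leq2a$, we also have
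\begin{align*}
 \nabla\phi\cdot\nabla(h^2) & \geq\frac{a}{\delta}f^2|\nabla\phi|^2-4a|f||\nabla\phi||\nabla f| \\
  & \geq\frac{a}{2\delta}f^2|\nabla\phi|^2-8a\delta|\nabla f|^2 \geq 2af^2|\nabla\phi|^2-|\nabla f|^2
\end{align*}
almost everywhere.
In combination with~\eqref{eqnTwoCon}, this gives
\begin{align*}
 V(h^2)\geq a\rho(f^2)-\nu(f^2)-\|\nabla f\|^2>B\rho(f^2).
\end{align*}
On the other hand, the product rule and~\eqref{eqnTwoCon} show that
\begin{align*}
 \|\nabla h\|^2\leq2(1+a)\|\nabla f\|^2+\frac{a^2}{2\delta^2}\int f^2|\nabla\phi|^2dx\leq\biggl(2(1+a)B+\frac{a^2}{4\delta^2}\biggr)\rho(f^2).
\end{align*}
The claim follows with $C=2(1+a)+a^2/(4\delta^2B)$, which is greater than $B$.
\end{proof}

\section{Eigenvalues of one sign}\label{secMain}

We can now compare the two counting functions.

\begin{theorem}\label{thmMain}
 Let $\Omega\subseteq\R^d$ be open, let $\omega$ be an admissible distribution and let $\dip$ be an admissible non-negative measure on $\Omega$.
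 For every $\lambda>0$, the following statements are valid:
\begin{enumerate}[label=(\roman*), ref=(\roman*), leftmargin=*, widest=iii]
\item\label{itmMaini} There is a constant $C_d$, depending only on $d$, such that
\begin{align}
 M(\lambda)\leq N(\lambda)\leq C_d\,M(C_d\lambda).
\end{align}
\item\label{itmMainii} If $M(35\lambda)=0$, then $N(\lambda)=0$.
\item\label{itmMainiii} If $d=1$, then $N(\lambda)\leq M(35\lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For disjoint condensers that are unstable at $\lambda$, the functions from Proposition~\ref{propNec} are orthogonal with respect to $Q_\lambda$.
This proves $M(\lambda)\leq N(\lambda)$.
Item~\ref{itmMainii} is Proposition~\ref{propSuff} with $O=\Omega$.

For any finite $n$ with $1\leq n\leq N(\lambda)$, there is a subspace $\cL$ that satisfies~\eqref{eqnNegSub} with $V=\lambda\omega+\lambda^2\dip$.
If $d=1$, then we apply Proposition~\ref{propSuff} to each interval from Proposition~\ref{propSturm} and obtain $M(35\lambda)\geq n$.
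If $d\geq2$, then the functions from Proposition~\ref{propLoc} satisfy
\begin{align*}
 Q_{C\lambda}(h_j)\leq\|\nabla h_j\|^2-C\,V(h_j^2)<0
\end{align*}
because $C\geq1$ and $\dip$ is non-negative.
Applying Proposition~\ref{propSuff} to each of the sets $O_j$ gives $M(35C\lambda)\geq n/C$.
Since $M$ is non-decreasing, we can take $C_d=35C$.
\end{proof}

In order to restate this in terms of eigenvalues, we put
\begin{align}
 \lambda_n & = \inf\{\lambda>0\,|\,N(\lambda)\geq n\}, & \Lambda_n & = \inf\max_{1\leq j\leq n}\Lambda(E_j,G_j),
\end{align}
where the second infimum runs over all families of $n$ disjoint condensers in $\Omega$.
Then $M(\lambda)$ is the number of all $n\in\N$ with $\Lambda_n<\lambda$.

For a generalized indefinite string, Proposition~\ref{propIndex} shows that $\lambda_n$ is the $n$-th positive eigenvalue as long as $n\leq N(\lambda)<\infty$ for some $\lambda$.
We call the positive spectrum {\em discrete} if $N(\lambda)$ is finite for all $\lambda>0$.
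By Lemma~\ref{lemOneD}, only condensers made of two intervals are needed to compute $\Lambda_n$.
For these, we denote the number~\eqref{eqnLambda} by $\Lambda(\alpha,a,b,\beta)$.
It is given explicitly by~\eqref{eqnOneCap}--\eqref{eqnOneEn}, and we set
\begin{align}
 \Lambda_\infty=\lim_{x\to L}\,\inf\bigl\{\Lambda(\alpha,a,b,\beta)\,\big|\,x<\alpha<a<b<\beta<L\bigr\}.
\end{align}

\begin{theorem}\label{thmString}
 For every generalized indefinite string $(L,\omega,\dip)$, the following statements are valid:
\begin{enumerate}[label=(\roman*), ref=(\roman*), leftmargin=*, widest=iii]
\item\label{itmStri} One has $\lambda_n\leq\Lambda_n\leq35\lambda_n$ for all $n\in\N$, and $\Lambda_n\to\Lambda_\infty$ as $n\to\infty$.
\item\label{itmStrii} The spectrum $\sigma$ omits an interval $(0,\varepsilon)$ for some $\varepsilon>0$ if and only if $\Lambda_\infty>0$.
\item The positive spectrum is discrete if and only if $\Lambda_\infty=\infty$.
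\item For each $p>0$, the positive spectrum is discrete with $\sum_n\lambda_n^{-p}<\infty$ if and only if $\sum_n\Lambda_n^{-p}<\infty$.
\end{enumerate}
 The same is true for the negative spectrum after replacing $\Wr$ with $-\Wr$.
\end{theorem}

\begin{proof}
The inequalities in~\ref{itmStri} restate $M(\lambda)\leq N(\lambda)\leq M(35\lambda)$.
If $\lambda>\Lambda_\infty$, then there are unstable condensers arbitrarily close to $L$, so that $M(\lambda)=\infty$.
If $0<\lambda<\Lambda_\infty$, then there is an $x<L$ such that $\alpha\leq x$ for every condenser that is unstable at $\lambda$.
In a disjoint family of these, at most one interval $(\alpha,\beta)$ is not contained in $(0,x)$.
For an interval $I\subseteq(0,x)$ and $f\in H_0^1(I)$, we have
\begin{align*}
 |\omega(f^2)| & \leq2|I|^{1/2}\|\Wr\|_{L^2(0,x)}\|f'\|^2, & \dip(f^2) & \leq|I|\,\dip([0,x])\,\|f'\|^2.
\end{align*}
By Proposition~\ref{propNec}, the lengths of the remaining intervals are thus bounded from below and $M(\lambda)$ is finite.
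This proves that $\Lambda_n\to\Lambda_\infty$.

The other claims follow from~\ref{itmStri} and Proposition~\ref{propIndex}.
For~\ref{itmStrii}, note that $\sigma\cap(0,\lambda)$ is a finite set as soon as $N(\lambda)$ is finite.
\end{proof}

\begin{remark}
When $\omega$ vanishes, inequality~\eqref{eqnUnstable} reads
\begin{align}
 \lambda^2\dip((a,b))>\frac{1}{a-\alpha}+\frac{1}{\beta-b},
\end{align}
which is a condition of Kac--Krein type.
In general, the term $\en(E)$ can not be left out.
For example, let $L=1$, $\dip=0$ and $\Wr(x)=\sin(mx)$ with $m\in\N$.
An integration by parts gives $|\omega(T^2)|\leq4\,\capa(E,G)/m$, so that the potentials $T$ alone detect no positive spectrum below $m/4$.
However, inserting $k(x)=(1+\cos(mx))/m$ on full periods shows that $\en((\frac14,\frac34))$ stays away from zero as $m\to\infty$, and hence $\lambda_1$ remains bounded.
\end{remark}

\begin{remark}
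Theorem~\ref{thmString} applies to all spectral problems that can be transformed into strings.
These include $2\times2$ canonical systems~\cite[Section~6]{EK16}, the half-line isospectral problem of the conservative Camassa--Holm flow~\cite[Section~6]{EK} and Hamiltonians with $\delta'$-interactions~\cite[Section~7]{EK}.
\end{remark}

\section{Schr\"odinger operators}\label{secSchr}

Let $V$ be an admissible potential on $\Omega$ and $z\in\R$.
If we take $\omega=z-V$ and $\dip=0$, then $N(1)$ is the number of eigenvalues of $-\Delta+V$ below $z$, and Theorem~\ref{thmMain} places it between $M(1)$ and $C_dM(C_d)$.
Here and below, eigenvalues are counted by negative subspaces of $C_\cc^\infty(\Omega)$.
This agrees with the rank of the spectral projection whenever the form is semibounded and closable.

\begin{corollary}
 Suppose that $\dip$ vanishes, so that $N(\lambda)$ is the number of negative eigenvalues of $-\Delta-\lambda\omega$.
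\begin{enumerate}[label=(\roman*), ref=(\roman*), leftmargin=*, widest=iii]
\item\label{itmSchri} The smallest constant $S\in[0,\infty]$ in the one-sided inequality
\begin{align}
 \omega(f^2)\leq S\,\|\nabla f\|^2, \quad f\in C_\cc^\infty(\Omega),
\end{align}
satisfies $1/\Lambda_1\leq S\leq35/\Lambda_1$.
\item The number $N(\lambda)$ is finite for all $\lambda>0$ if and only if $\Lambda_n\to\infty$.
\item For each $p>0$, one has $N(\lambda)=O(\lambda^p)$ as $\lambda\to\infty$ if and only if
\begin{align}
 \liminf_{n\to\infty}n^{-1/p}\Lambda_n>0.
\end{align}
\end{enumerate}
\end{corollary}

\begin{proof}
Since $S=1/\lambda_1$, Item~\ref{itmSchri} follows from $M\leq N$ and Theorem~\ref{thmMain}~\ref{itmMainii}.
The other two are consequences of Theorem~\ref{thmMain}~\ref{itmMaini}.
\end{proof}

For potentials of one sign, only capacities remain.
The lower bound in the next result is the familiar one (compare~\cite{GNY}), and the point is that it can be reversed.
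The case $\Omega=\R^2$ and $p=1$ characterizes semiclassical growth in the plane.

\begin{corollary}
 Let $V$ be an admissible non-negative measure on $\Omega$ and put
 \begin{align}
  \gamma_n=\sup\min_{1\leq j\leq n}\frac{V(E_j)}{\capa(E_j,G_j)},
 \end{align}
 where the supremum runs over all families of $n$ disjoint condensers.
 The number $\mathsf{N}(\alpha)$ of negative eigenvalues of $-\Delta-\alpha V$ satisfies
 \begin{align}
  \#\{n\,|\,\alpha\gamma_n>1\}\leq\mathsf{N}(\alpha)\leq C_d\,\#\{n\,|\,C_d^2\alpha\gamma_n>1\}, \quad \alpha>0.
 \end{align}
 In particular, $\mathsf{N}(\alpha)=O(\alpha^p)$ as $\alpha\to\infty$ if and only if $\gamma_n=O(n^{-1/p})$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thmMain}~\ref{itmMaini} with $\omega=0$, $\dip=V$ and $\lambda^2=\alpha$.
\end{proof}

The discreteness criteria of A.~M.~Molchanov~\cite{Mo} and of V.~Maz'ya and M.~Shubin~\cite{MS} concern potentials that are bounded from below.
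For these, the coupling constant plays no role.
If all couplings are considered at once, then the lower bound can be dropped.

\begin{corollary}
 Let $V\in L^\infty_\loc(\R^d)$ be real and let $\en$ be defined by~\eqref{eqnEn} with $\omega=-V$.
 The following conditions are equivalent:
\begin{enumerate}[label=(\roman*), ref=(\roman*), leftmargin=*, widest=ii]
\item\label{itmMoli} For every $\lambda>0$, the operator $-\Delta+\lambda V$ is bounded from below on $C_\cc^\infty(\R^d)$ and its Friedrichs extension has purely discrete spectrum.
\item\label{itmMolii} For every $\lambda>0$, one has
\begin{align}
 \frac{1}{|E|}\biggl(\capa(E,G)+\lambda\int_G VT^2dx-\lambda^2\en(E)\biggr)\to\infty
\end{align}
as the distance of $G$ from the origin tends to infinity.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\dip$ be the Lebesgue measure multiplied by $s>0$, so that $Q_\lambda$ is the form of $-\Delta+\lambda V-\lambda^2s$.
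If~\ref{itmMolii} fails for some $\lambda$, then for large $s$ there are infinitely many disjoint condensers that are unstable at $\lambda$.
Hence $N(\lambda)$ is infinite and~\ref{itmMoli} fails.

Conversely, suppose that~\ref{itmMolii} holds and fix $\lambda$, $s>0$.
Outside of some closed ball, no condenser is unstable at $35\lambda$, so that $Q_\lambda$ is non-negative there by Proposition~\ref{propSuff}.
Choose smooth functions with $\chi_1^2+\chi_2^2=1$ such that $\chi_2$ vanishes near this ball and $\chi_1$ has compact support in a larger ball $D$.
Then
\begin{align*}
 Q_\lambda(f)=Q_\lambda(\chi_1f)+Q_\lambda(\chi_2f)-\int\bigl(|\nabla\chi_1|^2+|\nabla\chi_2|^2\bigr)f^2dx\geq-C\int_Df^2dx
\end{align*}
for all $f\in C_\cc^\infty(\R^d)$ and some constant $C$, which proves semiboundedness.
Moreover,
\begin{align*}
 2Q_{\lambda/2}(f)\geq\|\nabla f\|^2+Q_\lambda(f)\geq\int_D|\nabla f|^2-Cf^2\,dx.
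\end{align*}
The Neumann Laplacian on $D$ has purely discrete spectrum and so $N(\lambda/2)$ is finite.
As $\lambda$ and $s$ were arbitrary, the min-max principle yields~\ref{itmMoli}.
\end{proof}

\appendix

\section{Families of annuli}\label{appAnn}

An annulus in $\R^d$ and its double are sets of the form
\begin{align}
 A & = \{x\,|\,r\leq|x-a|<R\}, & 2A & = \{x\,|\,r/2\leq|x-a|<2R\},
\end{align}
where $a\in\R^d$ and $0\leq r<R<\infty$.
The following result is the Euclidean case of a theorem by A.~Grigor'yan, Yu.~Netrusov and S.-T.~Yau~\cite[Theorem~1.1]{GNY}, which develops a construction of N.~Korevaar~\cite{Ko}.

\begin{theorem}\label{thmGNY}
 For each $d\in\N$, there is a constant $c\in(0,1]$ with the following property.
 If $m$ is a finite non-negative Borel measure on $\R^d$ without atoms and $k\in\N$, then there are annuli $A_1,\ldots,A_k$ such that $2A_1,\ldots,2A_k$ are pairwise disjoint and
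 \begin{align}
  m(A_j)\geq c\,\frac{m(\R^d)}{k}, \quad j=1,\ldots,k.
 \end{align}
\end{theorem}

\end{document}
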